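# Zero sets of rough Gaussian fields: equivalence, singularity, and the Slepian process

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Feldman–Hájek theorem for zero sets. Consider two stationary Gaussian fields on $\mathbb R^d$ of roughness $H\in(0,1)$, whose spectral densities $f,\tilde f$ have expansions in powers of $|\lambda|$. Their zero sets in a cube have equivalent laws if and only if $\tilde f/f=c+o(|\lambda|^{-(d-H)/2})$. Otherwise the zero sets, conditioned to be nonempty, are mutually singular. We also give a sufficient condition for equivalence that requires neither regularity nor isotropy. Finally, we prove the conjecture of Pitman and Tang that the Slepian zero set is equivalent to the Brownian one on every bounded interval, and show that their bridge-like process is singular with respect to Brownian bridge.

## 1. Introduction and main results

Let $B$ be standard Brownian motion and $\xi$ an independent standard normal variable. Pitman and Tang [14] studied the zeros of the Slepian process $S_t:=B_{t+1}-B_t$, which mark the bridges of length one in $B$. They showed that on $[0,1]$ this zero set is *equivalent* to that of $\xi+B$, meaning that the two laws are mutually absolutely continuous. They conjectured the same on every bounded interval. The obstacle is that on longer intervals the processes are no longer equivalent, even after normalization [16]. The general problem behind the conjecture is the following.

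**Question 1.1.** When do two Gaussian processes or fields have equivalent zero sets?

Fix a closed cube $Q\subset\mathbb R^d$, and regard $Z(X):=\{x\in Q;\ X(x)=0\}$ as a random compact set. Fix $0<H<1$ and put
$$\Delta:=d-H .$$
An even function $f$ has *order $H$* if $K^{-1}\le(1+|\lambda|)^{d+2H}f(\lambda)\le K$ on $\mathbb R^d$ for some $K$. It has a *power expansion* if, in addition,
$$f(\lambda)=|\lambda|^{-d-2H}\Big(b_0+\sum_{j=1}^m b_j|\lambda|^{-\gamma_j}+O(|\lambda|^{-\gamma_*})\Big)\quad\text{as }|\lambda|\to\infty,\tag{1.1}$$
where $0<\gamma_1<\dots<\gamma_m\le\Delta/2<\gamma_*$. Let $X,\tilde X$ be continuous centered stationary Gaussian fields with spectral densities $f,\tilde f$ of order $H$.

**Theorem 1.2.** *Assume that $f$ and $\tilde f$ have power expansions.*

1. *If $\tilde f/f=c+o(|\lambda|^{-\Delta/2})$ for some $c>0$, then $Z(X)$ and $Z(\tilde X)$ are equivalent.*
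2. *Otherwise their laws, conditioned on the sets being nonempty, are mutually singular.*

The condition in (1) may be written as
$$\int_{|\lambda|>1}(\tilde f/f-c)^2\,|\lambda|^{-H}d\lambda<\infty .$$
The classical condition for the fields themselves [17] has $c=1$ and no weight. Thus the dimension $d$ of space is replaced by the dimension $\Delta$ of the zero set.

The first half of Theorem 1.2 holds much more generally. Let $A_0:=\{|\lambda|<1\}$ and $A_n:=\{2^{n-1}\le|\lambda|<2^n\}$ for $n\ge1$.

**Theorem 1.3.** *Let $f,\tilde f$ be any densities of order $H$ with constant $K$, and let $\varepsilon_n:=\sup_{A_n}|\tilde f/f-1|$. Then*
$$\|\mathcal L(Z(X))-\mathcal L(Z(\tilde X))\|_{TV}^2\le C\sum_{n\ge0}2^{n\Delta}\varepsilon_n^2,\tag{1.2}$$
*where $C=C(d,H,K,Q)$. If the series converges, the zero sets are equivalent.*

**Corollary 1.4.**

1. *Let $B^H,B^{H'}$ be independent fractional Brownian motions, independent of $\xi$, with $H<H'<1$. The zero sets of $\xi+B^H+B^{H'}$ and $\xi+B^H$ on $[0,T]$ are equivalent if and only if $H'>(1+3H)/4$. For $H=1/2$ the threshold is $5/8$.*
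2. *Two Matérn fields, with densities $(\kappa^2+|\lambda|^2)^{-H-d/2}$ and different values of $\kappa>0$, have equivalent zero sets if and only if $d\le4$.*

The spectral density of $S$ vanishes periodically, so $S$ needs a separate argument.

**Theorem 1.5.** *For every $T>0$, the zero sets of $S$ and $\xi+B$ on $[0,T]$ are equivalent.*

The next result answers both parts of [14, Question 1.2] in the negative.

**Theorem 1.6.** *Let $F:=\inf\{t\ge0;\ S_t=0\}$. The law of the bridge-like process $(B_{F+u}-B_F;\ 0\le u\le1)$ is singular with respect to that of Brownian bridge.*

We now compare with earlier work. For fully observed Gaussian fields, the dichotomy is due to Feldman [5] and Hájek [8]. The threshold in Corollary 1.4(1) is then $H+1/4$, by Cheridito [3] and van Zanten [19]. In Corollary 1.4(2) it is $d\le3$, by Zhang [21], Anderes [1] and Pillai [13]. More generally, a field determines the expansion of its spectral density up to relative order $d/2$; see [22], where this result is credited to Castruccio.

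For zero sets, the measure class of Brownian zeros underlies Tsirelson's product systems [18]; see also Floricel [6]. Antunović et al. [2] studied how rough drifts change the Brownian zero set. We know of no earlier sharp criterion for Question 1.1.

To prove Theorem 1.3 we cut a perturbation off away from the zero set and integrate by parts on Wiener space. The principle that only the noise near a level set should count is familiar from the revealment bounds of Schramm and Steif [15] and Dewan and Muirhead [4].

For singularity, the difficulty is that the unobserved smooth part of the field can imitate a change of spectrum. We separate the two effects through the $k$-point densities of local time. The effect of the smooth part is bounded uniformly in $k$, while that of the spectrum is not. This half uses (1.1) in an essential way. We do not treat $H\ge1$.

**Organization of the paper.**

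- Section 2 proves Theorems 1.5 and 1.6.
- Section 3 proves Theorem 1.3 and Theorem 1.2(1).
- Section 4 proves Theorem 1.2(2) and Corollary 1.4.

## 2. The Slepian zero set and the bridge-like process

### 2.1. Slepian zeros on long intervals

We use the bridge construction of [14, Section 4.2] on a finer grid.

*Proof of Theorem 1.5.* We may take $T$ to be an integer. Put $Y:=\sqrt2(\xi+B)$. For $N\ge2$, consider the cells $[j/N,(j+1)/N]$. Let $b_j$ be $B$ minus its linear interpolation on cell $j$. The $b_j$ are i.i.d. Brownian bridges, independent of the values of $B$ on the grid.

On $[0,T]$, each $X\in\{S,Y\}$ is described by its vector $g^X$ of grid values and an independent vector of bridges, namely
$$\beta^S_j=b_{j+N}-b_j,\qquad \beta^Y_j=\sqrt2\,b_j,\qquad 0\le j<NT .$$
In each of these vectors, every coordinate involves a new independent increment or bridge. Hence $g^X$ has a positive density, and $\beta^X$ is a multidimensional Brownian bridge with nonsingular covariance matrix.

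Take $N=2$. On each cell in $[0,T-1]$, the pair $(X_t,X_{t+1})$ is a nondegenerate planar Brownian bridge whose endpoints have a joint density. It therefore misses the origin, so $Z(X)\cap(Z(X)+1)=\emptyset$ a.s. By compactness, the set $J_N$ of cells meeting $Z(X)$ satisfies $J_N\cap(J_N+N)=\emptyset$ for all large $N$.

Now fix $N$, a set $J$ with $J\cap(J+N)=\emptyset$, and a Borel family $\mathcal A$ of compact sets. The pairs $\{j,j+N\}$, $j\in J$, are disjoint. So $(\beta^S_j)_{j\in J}$ has the same law as $(\beta^Y_j)_{j\in J}$. Consequently, the two laws of $\eta^X:=(g^X,(\beta^X_j)_{j\in J})$ are equivalent.

Let $E$ be the set of values of $\eta$ for which

- every cell of $J$ contains a zero, and the zeros in these cells form a set in $\mathcal A$;
- the two endpoint values of every other cell have the same strict sign.

Then
$$\mathbb P(Z(X)\in\mathcal A,\ J_N=J)=\mathbb E[1_E(\eta^X)\,q^X(\eta^X)],$$
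where $q^X$ is the conditional probability that the other cells contain no zero. Given $\eta^X$, the remaining bridges are a translate of a nondegenerate multidimensional Brownian bridge. They have full support among continuous paths vanishing at both ends, so $q^X>0$ on $E$.

The displayed probability therefore vanishes for $S$ exactly when it vanishes for $Y$. A countable union over $(N,J)$ finishes the proof. ∎

### 2.2. The end of the bridge-like process

*Proof of Theorem 1.6.* For a continuous path $v$ with $v_1=0$, consider
$$\lim_{\epsilon\to0}\frac1{\log(1/\epsilon)}\int_\epsilon^1 v_{1-s}^2\,\frac{ds}{s^2}.\tag{2.1}$$
This depends only on the germ of $v$ at $1$. For Brownian bridge it equals $1$ a.s., by the ergodicity of Brownian scaling.

The time $F$ is finite, since the $S_n$ are i.i.d. and symmetric. So $a<F<a+\frac12$ for some $a\in\{0,\frac12,1,\dots\}$. For fixed $a$ and $t\in[a,a+\frac12]$, put
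$$U_t:=S_t/\sqrt2,\qquad V_t:=(B_{t+1}+B_t-B_{a+1}-B_a)/\sqrt2 .$$
The increments of $U$ and $V$ are independent standard Brownian motions. Given them, $U_a$ has a density, because it involves $B_{a+1}-B_{a+1/2}$. For almost sure statements we may thus take $U_a$ to be independent of the increments.

On $\{a<F<a+\frac12\}$, the time $F$ is the first zero of $U$. For small $s$, the bridge-like process $v$ satisfies
$$v_{1-s}=(U_{F-s}+V_{F-s}-V_F)/\sqrt2 .$$
By Williams' time reversal [20], this is the germ of $(\pm R_s+W_s)/\sqrt2$. Here $R$ is a three-dimensional Bessel process from $0$, and $W$ is an independent Brownian motion. The ergodicity of scaling for Brownian motion in $\mathbb R^4$ shows that (2.1) equals $(3+1)/2=2$. ∎

## 3. Absolute continuity between Gaussian zero sets

Subsection 3.1 collects two elementary lemmas. Subsection 3.2 proves (1.2), and Subsection 3.3 derives equivalence from it. Constants $c,C>0$ may change from line to line.

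### 3.1. Gaussian preliminaries

**Lemma 3.1.** *Let $(\zeta,Y)$ be centered and jointly Gaussian, where $\zeta$ is real with variance in $[K^{-1},K]$, and $Y$ lies in a separable Banach space with $\mathbb E\|Y\|\le K$. For $p\ge0$, $t>0$ and $u\in\mathbb R$,*
$$\mathbb E\big[(1+\|Y\|)^p;\ |\zeta-u|\le t(1+\|Y\|)\big]\le C_{p,K}\,t .$$

*Proof.* Write $Y=\zeta b+Y'$, with $\|b\|\le C$ and $Y'$ independent of $\zeta$. On $\{j-1\le|\zeta|<j\}$ we have $1+\|Y\|\le Cj(1+\|Y'\|)$. Integrating over $\zeta$ first bounds the expectation by
$$Ct\sum_{j\ge1}j^{p+1}e^{-c(j-1)^2}\,\mathbb E(1+\|Y'\|)^{p+1}.$$
Moments of Gaussian norms are comparable, so this is at most $Ct$. ∎

**Lemma 3.2.** *Let $X$ have a spectral density of order $H$.*

1. *Adding an independent smooth field to $X$ gives an equivalent law on $\mathcal C(Q)$. In particular, two densities of order $H$ that agree outside a bounded set give equivalent laws.*
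2. *For each closed cube, almost surely, if $X$ has a zero in the cube then it takes both signs there.*

*Proof.* The Cameron–Martin space of $X$ is the Sobolev space $W^{d/2+H,2}(\mathbb R^d)$, which contains $\mathcal C_c^\infty$. This gives the first claim. For the second claim in (1), write each field as a field with density $f\wedge\tilde f$ plus an independent smooth field.

For (2), subdivide so that $\operatorname{Cov}(X(x),X(x_0))>0$ on the cube, for a point $x_0$ in it. Regress $X$ on $X(x_0)$ and condition on the residual. The minimum and maximum of $X$ are then strictly increasing functions of $X(x_0)$, so neither has an atom at $0$. ∎

By (1), the equivalence and singularity statements in Theorems 1.2 and 1.3 also hold for every other level set.

### 3.2. Integration by parts near the zero set

*Proof of (1.2).* By Lemma 3.2(2), $Z(X)$ is a.s. a fixed measurable function of the signs of $X$ on a countable dense set. It suffices to bound the difference of expectations of
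$$g(\operatorname{sgn}X(x_1),\dots,\operatorname{sgn}X(x_k)),\qquad |g|\le1,\quad x_i\in Q .$$
By convergence of finite-dimensional laws, we may assume that $\tilde f=f$ for $|\lambda|\ge2^N$, provided our bound does not depend on $N$.

Extend $g$ multi-affinely to $[-1,1]^k$. Replace $\operatorname{sgn}$ by a smooth $[-1,1]$-valued function that agrees with it outside $[-\eta,\eta]$, where $\eta\le2^{-NH}$. Call the resulting functional $G$, so that $|G|\le1$. We shall let $\eta\to0$ at the end.

**Step 1: interpolation.** Build fields $X_\theta$, $0\le\theta\le1$, from one white noise, with spectral amplitudes $h_\theta:=(1-\theta)f^{1/2}+\theta\tilde f^{1/2}$. Then
$$\partial_\theta X_\theta=V=\sum_{n\le N}V_n,$$
where $V_n$ has amplitude $(\tilde f^{1/2}-f^{1/2})1_{A_n}$.

Fix $\theta$ and write $X=X_\theta$. Let $\mathcal H$ be its Cameron–Martin space, whose norm is uniformly equivalent to that of $W^{d/2+H,2}$. Let $D_u$ denote the Malliavin derivative in the direction $u\in\mathcal H$. Then $D_uX=u$ and $D_uV_n=T_nu$, where $T_n$ is a Fourier multiplier supported in $A_n$ and bounded by $C\varepsilon_n$.

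**Step 2: localization.** A *cube of level $n\le N$* is a set $I=2^{-n}(j+[-1,1]^d)$, $j\in\mathbb Z^d$, that meets $Q$. Put $I^*:=2^{-n}(j+[-2,2]^d)$. Below, $n$ always denotes the level of $I$.

Let $\varphi_I\ge0$ be translates and dilates of one smooth function, with $\varphi_I$ supported in $I$, which at each level sum to $1$ on $Q$ and to at most $1$ elsewhere. Choose a smooth $[0,1]$-valued function $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
$$\mu_I:=2^{nH}\min_{I^*}|X|,\qquad \chi_I:=\chi(\mu_I),\qquad v_I:=\varphi_IV_n,\qquad \widehat V:=\sum_I\chi_Iv_I .$$
The variable $\chi_I$ is Lipschitz for the uniform norm. Hence it is Malliavin differentiable, and a.s., for all $u\in\mathcal H$,
$$|D_u\chi_I|\le C2^{nH}\sup_{I^*}|u|\;1(1\le\mu_I\le2).\tag{3.1}$$
In particular $\widehat V\in\mathbb D^{1,2}(\mathcal H)$.

If $x\in Q$ and $|X(x)|\le2^{-NH}$, then $\widehat V(x)=V(x)$. Therefore
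$$\partial_\theta\mathbb E\,G(X_\theta)=\mathbb E\langle DG,\widehat V\rangle_{\mathcal H}=\mathbb E[G\operatorname{div}\widehat V],\tag{3.2}$$
where $\operatorname{div}$ is the Skorokhod integral. We use its isometry [12, Section 1.3]:
$$\mathbb E(\operatorname{div}\widehat V)^2=\mathbb E\|\widehat V\|_{\mathcal H}^2+\mathbb E\operatorname{tr}(D\widehat V\circ D\widehat V).\tag{3.3}$$
Here $D\widehat V=\mathsf A+\mathsf B$, where
$$\mathsf Au:=\sum_I\chi_I\varphi_IT_nu,\qquad \mathsf Bu:=\sum_I(D_u\chi_I)\,v_I .$$

**Step 3: norms.** For a smooth function $u$, put $[u]_I:=\max_{|\alpha|\le2d}2^{n(H-|\alpha|)}\sup_I|\partial^\alpha u|$. If each $u_I$ is supported in $I$, then
$$\Big\|\sum_Iu_I\Big\|_{\mathcal H}^2\le C\sum_I[u_I]_I^2 .\tag{3.4}$$
Indeed, let $u_n$ be the sum over level $n$, and $a_n^2$ the corresponding sum on the right. Bounded overlap and interpolation give $\|u_n\|_{W^{t,2}}\le Ca_n2^{n(t-d/2-H)}$ for $0\le t\le2d$. Taking $t=d/2+H\pm\frac12$ bounds the $W^{d/2+H,2}$ inner product of $u_n$ and $u_m$ by $C2^{-|n-m|/2}a_na_m$. This proves (3.4).

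We have $\mathbb E|\partial^\alpha V_n(x)|^2\le C_\alpha\varepsilon_n^22^{2n(|\alpha|-H)}$. By Sobolev embedding, $[v_I]_I\le\varepsilon_n\zeta_I$, where $\zeta_I$ is a Gaussian norm with uniformly bounded mean. The oscillation of $2^{nH}X$ on $I^*$ also has bounded mean, by Dudley's bound. Lemma 3.1, applied to the value of $X$ at the center of $I$, yields
$$\mathbb E[(1+\zeta_I)^2;\ \mu_I\le2]\le C2^{-nH}.\tag{3.5}$$

Write $\Sigma:=\sum_n2^{n\Delta}\varepsilon_n^2$. There are $O(2^{nd})$ cubes of level $n$, so (3.4) and (3.5) give $\mathbb E\|\widehat V\|_{\mathcal H}^2\le C\Sigma$.

The quantity $\|\mathsf A\|_{HS}^2$ is the mean of $\|\sum_I\chi_I\varphi_IV_n'\|_{\mathcal H}^2$ over an independent copy $(V_n')$ of $(V_n)$. The same estimates give $\mathbb E|\operatorname{tr}\mathsf A^2|\le\mathbb E\|\mathsf A\|_{HS}^2\le C\Sigma$.

**Step 4: the remaining traces.** We have
$$\operatorname{tr}\mathsf B^2=\sum_{I,J}D_{v_J}\chi_I\;D_{v_I}\chi_J .$$
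Consider a nonzero term in which $J$ has level $m\ge n+2$. By (3.1), $J^*$ meets $I$, so $J^*\subset I^*$. It follows that
$$2\ge\mu_J\ge2^{(m-n)H}\mu_I\ge2^{(m-n)H}.$$
Thus only nearby cubes whose levels differ by at most $1+1/H$ contribute. By (3.1) and (3.5),
$$\mathbb E|\operatorname{tr}\mathsf B^2|\le C\sum_I\varepsilon_n^2\,\mathbb E[\zeta_I^2;\ \mu_I\le2]\le C\Sigma .$$

Finally, $\operatorname{tr}\mathsf{AB}=\sum_ID_{\mathsf Av_I}\chi_I$. The Fourier transform of $v_I$ is bounded by $C\varepsilon_n\zeta_I2^{-n(d+H)}(1+2^{-n}|\lambda|)^{-2d}$. Integrating over $A_m$ gives
$$\sup|T_mv_I|\le C\varepsilon_m\varepsilon_n\zeta_I\,2^{-nH}2^{-d|n-m|}.$$
Since $\sup|\mathsf Av_I|\le\sum_m\sup|T_mv_I|$, we obtain
$$\mathbb E|\operatorname{tr}\mathsf{AB}|\le C\sum_{n,m}2^{n\Delta}\varepsilon_n\varepsilon_m2^{-d|n-m|}\le C\Sigma,$$
where the last step uses $d>\Delta/2$.

By (3.2) and (3.3), $|\partial_\theta\mathbb E\,G(X_\theta)|\le C\sqrt\Sigma$. Integrate over $\theta$ and let $\eta\to0$. ∎

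### 3.3. From total variation to equivalence

*End of the proof of Theorem 1.3.* Let $X^{(M)}$ have density $\tilde f$ on $\{|\lambda|<2^M\}$ and $f$ elsewhere. By Lemma 3.2, $Z(X^{(M)})$ is equivalent to $Z(X)$. If the series converges, (1.2) shows that $Z(X^{(M)})$ converges to $Z(\tilde X)$ in total variation. Hence every null event for $Z(X)$ is null for $Z(\tilde X)$. The converse follows by symmetry. ∎

*Proof of Theorem 1.2(1).* Multiplying $X$ by $\sqrt c$ does not change its zeros, so assume $c=1$. The two expansions then agree, and $\varepsilon_n=O(2^{-n\gamma})$ for some $\gamma>\Delta/2$. Apply Theorem 1.3. ∎

## 4. Singularity between Gaussian zero sets

Subsection 4.1 reduces the problem to fields made of independent layers. Subsection 4.2 recovers local time from the zero set. Subsection 4.3 expands the conditional moments of local time, and Subsection 4.4 constructs a test from them.

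### 4.1. Independent layers and local time

Fix a smooth radial function $\phi$ supported in $\{|x|<\frac12\}$, with $\int\phi\ne0$ and $\int\phi^2=1$. Put $r:=\phi*\phi$. Suppose that
$$w(t)=1+\sum_{j=1}^mc_jt^{\gamma_j}\in[\tfrac12,2]\quad\text{for }0<t\le1 .$$
With $W$ a white noise, define
$$X(x):=\int_0^1\!\!\int_{\mathbb R^d}\phi\Big(\frac{x-z}t\Big)\,t^{H-(d+1)/2}\sqrt{w(t)}\;W(dz,dt).\tag{4.1}$$
Its covariance is $\int_0^1r(x/t)t^{2H-1}w(t)\,dt$. Its spectral density is positive and continuous, and at infinity it equals
$$(2\pi)^{-d}\int_0^1\hat\phi(t\lambda)^2t^{d+2H-1}w(t)\,dt=|\lambda|^{-d-2H}\Big(\nu_0+\sum_jc_j\nu_j|\lambda|^{-\gamma_j}\Big)+O(|\lambda|^{-\infty}),$$
with all $\nu_j>0$.

A common dilation of space makes the ratios $b_j/b_0$ in (1.1) as small as we wish for both fields. By Theorem 1.2(1), it is then enough to prove Theorem 1.2(2) for two fields (4.1) whose weights satisfy
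$$\tilde w(t)-w(t)=c_*t^\gamma+o(t^\gamma),\qquad c_*\ne0,\quad 0<\gamma\le\Delta/2.\tag{4.2}$$
We use one list of exponents $\gamma_j$ for both weights. Everything before Subsection 4.4 applies to either field.

From now on, scales $0<\delta\le s\le1$ are powers of $2$, and $\rho:=s/\delta$. Split $X=X^s+X_s$, where $X^s$ comes from $t>s$ and $X_s$ from $t\le s$. Let $\mathcal F_s$ be generated by the noise with $t>s$. The field $X^s$ is smooth, and $X_s$ has range of dependence $s$.

Write $\mathbb B(x,s)$ for a closed ball and $\mathbb B:=\mathbb B(0,1)$. Put $P:=4d+3$ and
$$\Lambda=\Lambda_s(x):=1+\sum_{1\le|\alpha|\le P}s^{|\alpha|-H}\sup_{\mathbb B(x,2s)}|\partial^\alpha X^s| .$$
Since $\mathbb E|\partial^\alpha X^s(x)|^2\le C_\alpha s^{2H-2|\alpha|}$ for $|\alpha|\ge1$, each moment of $\Lambda$ is bounded uniformly in $s$.

Let $p^s_{x_1,\dots,x_k}$ be the density of $(X_s(x_i))_{i\le k}$. The layers at $x_i$ with $t<\min_{j<i}|x_i-x_j|$ are independent of the preceding coordinates. Hence
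$$p^s_{x_1,\dots,x_k}\le C^k\prod_{i=1}^k\Big(s\wedge\min_{j<i}|x_i-x_j|\Big)^{-H}.\tag{4.3}$$
This bound is locally integrable. The usual moment construction [7] therefore gives the local time measure $L(dx)=\delta_0(X(x))\,dx$ as a limit of mollifications in every $L^p$. By dominated convergence,
$$\mathbb E[L(dx_1)\cdots L(dx_k)\mid\mathcal F_s]=p^s_{x_1,\dots,x_k}\big(X^s(x_1),\dots,X^s(x_k)\big)\,dx_1\cdots dx_k .\tag{4.4}$$
For $k=1$ we denote this density by $\ell_s(x)$.

**Lemma 4.1.** *Let $\Phi(x)$ be a square-integrable stationary functional of $X$ restricted to $\mathbb B(x,2\delta)$. Let $U:=\int g(x)\Phi(x)\,dx$, with $g$ bounded and compactly supported. Then*
$$\mathbb E(U-\mathbb E[U|\mathcal F_s])^2\le C\delta^d\,\mathbb E\Phi(0)^2+C\sum_{\delta\le t<s}t^d\,\mathbb E\big(\mathbb E[\Phi(0)|\mathcal F_t]\big)^2,$$
*where $t$ runs over powers of $2$.*

*Proof.* Decompose into the orthogonal increments $U-\mathbb E[U|\mathcal F_\delta]$ and $\mathbb E[U|\mathcal F_t]-\mathbb E[U|\mathcal F_{2t}]$. Given $\mathcal F_{2t}$, the field $\mathbb E[\Phi(x)|\mathcal F_t]$ has range of dependence $6t$. Given $\mathcal F_\delta$, the field $\Phi$ has range $6\delta$. Bound the nonzero conditional covariances by Cauchy–Schwarz. ∎

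### 4.2. Local time as a function of the zero set

The next lemma is a version of Lévy's *mesure du voisinage* [11].

**Lemma 4.2.** *There is $\kappa\in(0,\infty)$, independent of $w$, such that for $g\in\mathcal C_c(Q^\circ)$,*
$$\delta^{-H}\int g(x)\,1(\operatorname{dist}(x,Z(X))\le\delta)\,dx\to\kappa L(g)\quad\text{in }L^2 .$$
*Consequently, $L|_{Q^\circ}$ is a.s. the same measurable function of the zero set for $w$ and for $\tilde w$.*

*Proof.* Let $\Phi(x):=\delta^{-H}1(X\text{ has a zero in }\mathbb B(x,\delta))$. Such a zero forces
$$|X_s(x)+X^s(x)|\le\operatorname{osc}_{\mathbb B(x,\delta)}X_s+C\delta^H\Lambda .$$
Lemma 3.1, applied conditionally to $s^{-H}X_s(x)$, gives $\mathbb E[\Phi|\mathcal F_s]\le Cs^{-H}\Lambda$. Applied to $X(x)$, it gives $\mathbb E[\Phi\Lambda]\le C$. Thus
$$\mathbb E(\mathbb E[\Phi|\mathcal F_s])^2=\mathbb E[\Phi\,\mathbb E[\Phi|\mathcal F_s]]\le Cs^{-H},\qquad \mathbb E\Phi^2\le C\delta^{-H}.$$
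By Lemma 4.1, $U:=\int g\Phi$ satisfies $\mathbb E(U-\mathbb E[U|\mathcal F_s])^2\le Cs^\Delta$, uniformly in $\delta\le s$.

Now fix $s$ and write
$$X_s(x+\delta y)=b(y)X_s(x)+\delta^HY_\delta(y),\qquad y\in\mathbb B,$$
with $Y_\delta$ independent of $X_s(x)$ and $b=1+O(\delta^{2H})$. As $\delta\to0$, $Y_\delta$ converges in law in $\mathcal C(\mathbb B)$, with bounded moments. Its limit is the fractional Brownian field $Y$ with variogram $2\int_0^\infty(1-r(y/t))t^{2H-1}dt$, which does not depend on $w$.

There is a zero in $\mathbb B(x,\delta)$ exactly when $X_s(x)$ lies in the range of
$$y\mapsto-\big(X^s(x+\delta y)+\delta^HY_\delta(y)\big)/b(y).$$
Given $\mathcal F_s$, this range is an interval containing $-X^s(x)$, of length $\delta^H(\operatorname{osc}Y_\delta+o(1)(1+\|Y_\delta\|_\infty))$. Hence $\mathbb E[\Phi(x)|\mathcal F_s]\to\kappa\ell_s(x)$, where $\kappa:=\mathbb E\operatorname{osc}_{\mathbb B}Y$. By domination, $\mathbb E[U|\mathcal F_s]\to\kappa\,\mathbb E[L(g)|\mathcal F_s]$ in $L^2$. Letting $s\to0$ proves the convergence.

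For the last assertion, choose one subsequence along which convergence is almost sure for both weights and for a countable dense family of $g$. ∎

**Lemma 4.3.** *Almost surely, $Z(X)\neq\emptyset$ implies $L(Q^\circ)>0$.*

*Proof.* We first show that every point has infinitely many scales of moderate oscillation, in the spirit of Kahane's slow points [10]. Let $J_m(x)$ be the dyadic cube of side $2^{-m}$ containing $x$. Put $Y_m:=X^{2^{-m}}-X^{2^{1-m}}$ and
$$\zeta_m(x):=2^{mH}\sup_{J_m(x)}\big(|Y_m|+2^{-m}|\nabla Y_m|\big).$$
For fixed $x$, these variables are independent, with $\mathbb Ee^{\zeta_m(x)}\le C$. The sum $\sum_{m\le n}\zeta_m(x)$ depends on $x$ only through $J_n(x)$. A union bound and Borel–Cantelli give $\sum_{m\le n}\zeta_m(x)\le Cn$ for all $x\in Q$ and all large $n$, with $C$ deterministic.

Put $\omega_n(x):=\sum_m2^{-\min(H,1-H)|n-m|}\zeta_m(x)$. Averaging over $n$ shows that $\liminf_n\omega_n(x)\le C$ for every $x\in Q$.

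If $Z(X)\ne\emptyset$, Lemma 3.2 provides a zero $x\in Q^\circ$. For $s=2^{-n}$ we have $|X^s(x)|=|X_s(x)|\le s^H\omega_n(x)$, and $|\nabla X^s|\le s^{H-1}\omega_n(x)$ on $J_n(x)$. So, for a deterministic $C_0$, the following $\mathcal F_s$-event occurs for infinitely many $s$: some dyadic cube $J\subset Q^\circ$ of side $s$ satisfies $\sup_J|X^s|\le C_0s^H$.

On this event, (4.3) and (4.4) give
$$\mathbb E[L(J)|\mathcal F_s]\ge cs^\Delta,\qquad \mathbb E[L(J)^2|\mathcal F_s]\le Cs^{2\Delta}.$$
Hence $\mathbb P(L(Q^\circ)>0\mid\mathcal F_s)\ge c$. Lévy's zero–one law concludes the proof. ∎

### 4.3. An expansion uniform in the number of points

Let $\mathcal Y$ be the disjoint union, over $k\ge1$, of the sets of $k$-tuples of distinct points in $\mathbb B^\circ$, each with Lebesgue measure. For $y\in\mathcal Y$, a function $v$ gives a vector $v_y$, and a kernel $G$ gives a matrix $G_y$. We identify a function of $z-z'$ with a kernel. Define
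$$A^{(\gamma)}:=\int_0^1r(\cdot/t)\,t^{2H+\gamma-1}dt,\qquad A:=A^{(0)},\qquad T:=\sum_jc_j\delta^{\gamma_j}A^{(\gamma_j)} .$$
The field $\delta^{-H}X_s(x+\delta\,\cdot)$ has covariance
$$\Gamma:=A+T+\int_1^\rho r(\cdot/t)\,t^{2H-1}w(\delta t)\,dt .$$

Put $v:=\delta^{-H}X^s(x+\delta\,\cdot)$ and $L_{x,\delta}(E):=\delta^{-\Delta}L(x+\delta E)$. By (4.4), the moment densities of $L_{x,\delta}$ given $\mathcal F_s$ are $\delta^H\pi_\delta(y)R(y)$, where
$$\pi_\delta(y):=\det\big(2\pi(A+T)_y\big)^{-1/2},\qquad R(y):=\delta^{-H}\Big(\frac{\det(A+T)_y}{\det\Gamma_y}\Big)^{1/2}e^{-\frac12\langle v_y,\Gamma_y^{-1}v_y\rangle}.$$

**Proposition 4.4.** *There are a finite-dimensional space $\mathcal N$ of bounded continuous functions on $\mathcal Y$ and a continuous function $e$ with $\inf_{\mathcal Y}e>0$, both common to $w$ and $\tilde w$, such that*
$$\mathbb E\|R\|_\infty^2\le Cs^{-H},\qquad \mathbb E\operatorname{dist}_\infty(R,\mathcal N)^2\le Cs^{-H}\rho^{-2d}.\tag{4.5}$$
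*Moreover, $\|R\|_\infty\le Cs^{-H}$, and for fixed $s$ we have $\|R-\ell_s(x)e\|_\infty\to0$ a.s. as $\delta\to0$.*

*Proof.* **Step 1: norms.** For a function $q$ and a symmetric kernel $E$, set
$$|q|:=\sup_y|A_y^{-1/2}q_y|,\qquad \|E\|:=\sup_y\|A_y^{-1/2}E_yA_y^{-1/2}\|_{\rm op}.$$
Define $\|E\|_1$ in the same way with the trace norm. Since $0\le A^{(\gamma)}\le A$ as kernels, $\|A^{(\gamma)}\|\le1$.

The reproducing kernel space of $A$ is $W^{d/2+H,2}$, so $|q|\le C\|q\|_{\mathcal C^{d+1}(2\mathbb B)}$. Cutting off a smooth kernel and expanding it in a Fourier series of rank-one kernels then gives
$$\|E\|_1\le C\|E\|_{\mathcal C^P(2\mathbb B\times2\mathbb B)}.$$
In particular, $\|r(\cdot/t)-1\|_1\le Ct^{-2}$ for $t\ge1$.

**Step 2: decomposition of $\Gamma$.** Choose $\rho_0$ so large that
$$G:=A+\int_1^{\rho_0}r(\cdot/t)\,t^{2H-1}dt+\int_{\rho_0}^\infty(r(\cdot/t)-1)\,t^{2H-1}dt$$
satisfies $G\ge A/2$. Note that $\|G-A\|_1<\infty$. We have $\Gamma=G+T+E+M$, where $M$ is the constant kernel
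$$M:=\int_1^\rho t^{2H-1}w(\delta t)\,dt-\int_1^{\rho_0}t^{2H-1}dt,$$
and
$$E:=\sum_jc_j\int_1^\rho(r(\cdot/t)-1)(\delta t)^{\gamma_j}t^{2H-1}dt-\int_\rho^\infty(r(\cdot/t)-1)\,t^{2H-1}dt .$$

For large $\rho$ we have $M\asymp\rho^{2H}$. In that range put
$$\sigma:=M^{-1/2},\qquad \zeta:=\sigma v(0),\qquad q:=v-v(0),\qquad z:=(\sigma,\sigma\zeta,q,T,E).$$
We measure $q$, $T$ and $E$ in the norms $|\cdot|$, $\|\cdot\|$ and $\|\cdot\|_1$ respectively. Let $h:=s^{-H}X^s(x)$, so that $|\zeta|\asymp|h|$.

We claim that there are $\eta\in(0,1)$ and a fixed finite-dimensional space $\mathcal E$ such that
$$\|z\|\le C\rho^{-\eta}(\Lambda+|h|),\qquad \operatorname{dist}(z,\mathcal E)\le C\rho^{-d}\Lambda .\tag{4.6}$$
The first bound follows from $|q|\le C\rho^{H-1}\Lambda$ and from $\delta t\le t/\rho\le1$ for $t\le\rho$.

For the second, $T$ already lies in a fixed finite-dimensional space. The function $q$ is within $C\rho^{H-P}\Lambda$ of its Taylor polynomial of degree $P-1$. Let $r_P$ be the remainder of $r$ after its Taylor polynomial of degree $P-1$, so that $\|r_P(\cdot/t)\|_1\le Ct^{-P}$. Then $E$ is within $C\rho^{2H-P}$ of a polynomial of degree less than $P$ plus a linear combination of the fixed kernels $\int_1^\infty r_P(\cdot/t)\,t^{2H+\gamma_j-1}dt$. This proves (4.6).

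**Step 3: an explicit formula.** Drop the subscript $y$, and put
$$G':=G+T+E,\qquad \alpha:=\langle1,G'^{-1}1\rangle,\qquad \beta:=\langle1,G'^{-1}q\rangle/\alpha .$$
The formulas for a rank-one perturbation give $\det\Gamma=(1+M\alpha)\det G'$ and
$$\langle v,\Gamma^{-1}v\rangle=\langle q,G'^{-1}q\rangle-\alpha\beta^2+\frac{(\zeta+\sigma\beta)^2}{1+\sigma^2/\alpha}.$$
Therefore
$$R=\delta^{-H}\sigma e^{-\zeta^2/2}\,\Psi(z),\tag{4.7}$$
where
$$\Psi(z):=\Big(\frac{\det(A+T)}{(\sigma^2+\alpha)\det G'}\Big)^{1/2}\exp\Big(-\frac12\Big[\langle q,G'^{-1}q\rangle-\alpha\beta^2+\frac{2\beta(\sigma\zeta)+\sigma^2\beta^2-(\sigma\zeta)^2/\alpha}{1+\sigma^2/\alpha}\Big]\Big).$$

On a fixed neighborhood of $z=0$, the function $\log\Psi$ and each of its derivatives are bounded uniformly in $y\in\mathcal Y$. To see this, conjugate all matrices by $A_y^{-1/2}$. In such a neighborhood $A/4\le G'\le CA$, whence $c\le\alpha\le C$. With $E':=G-A+E$, the determinants are controlled by
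$$\log\frac{\det G'}{\det(A+T)}=\int_0^1\operatorname{tr}\big[(A+T+\theta E')^{-1}E'\big]\,d\theta .$$
Here $A+T+\theta E'\ge A/4$ and $\|E'\|_1\le C$. Every derivative of the trace still contains a factor bounded in trace norm. So none of these bounds depends on the number of points.

Fix an integer $n\ge d/\eta$. Let $\mathcal N$ be spanned by the Taylor coefficients of $\Psi|_{\mathcal E}$ at $0$ of order less than $n$. These are bounded continuous functions on $\mathcal Y$. Put $e:=\sqrt{2\pi}\,\Psi(0)$, which is bounded below.

**Step 4: conclusion.** For every $\rho\ge1$,
$$\|R\|_\infty\le Cs^{-H}\exp(-ch^2/\Lambda^2).\tag{4.8}$$
Indeed, the determinant ratio in $R$ is at most $1$, and by Step 3 it is at most $C\rho^{-2H}$ for large $\rho$. Also,
$$\langle v,\Gamma^{-1}v\rangle\ge\frac{v(y_1)^2}{\Gamma(y_1,y_1)}\ge c(|h|-C\Lambda)_+^2\ge ch^2/\Lambda^2-C .$$

Next we claim that
$$\operatorname{dist}_\infty(R,\mathcal N)\le Cs^{-H}\rho^{-d}(\Lambda+|h|)^n\exp(-ch^2/\Lambda^2).\tag{4.9}$$
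If $\rho^{-\eta}(\Lambda+|h|)$ is below a small constant, this follows from (4.6), (4.7) and Taylor's formula. Otherwise it follows from (4.8).

Apply Lemma 3.1 to the events $\{|X^s(x)|\le js^H\Lambda\}$ and sum over $j\ge1$. This gives
$$\mathbb E\big[(\Lambda+|h|)^p\exp(-ch^2/\Lambda^2)\big]\le C_ps^H,$$
the case $s=1$ being trivial. Now (4.5) follows from (4.8) and (4.9).

Finally, fix $s$ and let $\delta\to0$. Then $z\to0$ and $\delta^{2H}M\to\operatorname{Var}X_s(x)$. The asserted limit follows from (4.7). ∎

### 4.4. A test that separates the two zero sets

Let $\mathbb P,\tilde{\mathbb P}$ govern the fields with weights $w,\tilde w$. By (4.2), uniformly on compact subsets of $\mathcal Y$,
$$\frac{\tilde\pi_\delta}{\pi_\delta}=1-\frac{c_*}2\delta^\gamma\tau+o(\delta^\gamma),\qquad \tau(y):=\operatorname{tr}\big(A_y^{-1}A^{(\gamma)}_y\big).\tag{4.10}$$

**Lemma 4.5.** *There is $a\in\mathcal C_c(\mathcal Y)$ such that $\int a\psi=0$ for all $\psi\in\mathcal N$, and $\int a\tau e=1$.*

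*Proof.* Let $y$ consist of the points of a grid of mesh $\epsilon$ in $\mathbb B^\circ$. The layers $t\le\epsilon$ show that $A_y^{(\gamma)}\ge c\epsilon^{2H+\gamma}\,\mathrm{Id}$.

Each diagonal entry of $A_y^{-1}$ is the reciprocal of the conditional variance of one coordinate given the others. Comparison with a neighboring grid point bounds this variance by $C\epsilon^{2H}$. Hence
$$\tau(y)\ge c\epsilon^{\gamma-d}\to\infty\quad\text{as }\epsilon\to0 .$$
Thus $\tau e$ is unbounded, so it does not belong to $\mathcal N$. Since $\mathcal N$ is finite-dimensional, linear algebra provides $a$. ∎

*Proof of Theorem 1.2(2).* Fix a closed cube $Q'\subset Q^\circ$. Under both laws, using the same function $\pi_\delta$, define
$$\Phi_\delta(x):=\delta^{-H}\int_{\mathcal Y}\frac{a(y)}{\pi_\delta(y)}\,L_{x,\delta}(dy_1)\cdots L_{x,\delta}(dy_k),\qquad U_\delta:=\int_{Q'}\Phi_\delta(x)\,dx .$$
By Lemma 4.2, for small $\delta$ the variable $U_\delta$ is the same function of the zero set under both laws.

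Only finitely many $k$ occur, and $a/\pi_\delta$ is bounded uniformly in $\delta$. By (4.3) with $s=1$, $\mathbb EL_{x,\delta}(\mathbb B)^j\le C_j\delta^H$ for every integer $j\ge1$. Hence $\mathbb E\Phi_\delta(x)^2\le C\delta^{-H}$ under either law.

The conditional means are
$$\mathbb E[\Phi_\delta(x)|\mathcal F_s]=\int aR,\qquad \tilde{\mathbb E}[\Phi_\delta(x)|\mathcal F_s]=\int a\,\frac{\tilde\pi_\delta}{\pi_\delta}\,\tilde R .\tag{4.11}$$
The function $a$ annihilates $\mathcal N$. So (4.5) and (4.10) bound the second moment of each conditional mean by $Cs^{-H}(\rho^{-2d}+\delta^{2\gamma})$. Applying Lemma 4.1 with $s=1$ and adding the squared mean, we get under either law
$$\mathbb EU_\delta^2\le C\delta^\Delta+C\sum_{\delta\le t\le1}t^\Delta\big((\delta/t)^{2d}+\delta^{2\gamma}\big)\le C(\delta^\Delta+\delta^{2\gamma}).$$
Since $\gamma\le\Delta/2$, the variables $\delta^{-\gamma}U_\delta$ are bounded in both $L^2$ spaces.

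For fixed $s$, Proposition 4.4, (4.10) and (4.11) give the $L^2$ limits
$$\mathbb E[\delta^{-\gamma}U_\delta|\mathcal F_s]\to0,\qquad \tilde{\mathbb E}[\delta^{-\gamma}U_\delta|\mathcal F_s]\to-\frac{c_*}2\,\tilde{\mathbb E}[L(Q')|\mathcal F_s].$$
The $\mathcal F_s$ generate all the noise as $s\downarrow0$. Therefore $(\delta^{-\gamma}U_\delta,\delta^{-\gamma}U_\delta)$ converges weakly to $(0,-\frac{c_*}2L(Q'))$ in $L^2(\mathbb P)\oplus L^2(\tilde{\mathbb P})$.

By Mazur's lemma, a sequence of convex combinations converges strongly, and a subsequence converges almost surely under both laws. We obtain a measurable function $\Theta_{Q'}$ of the zero set such that
$$\Theta_{Q'}=0\quad\mathbb P\text{-a.s.},\qquad \Theta_{Q'}=-\frac{c_*}2L(Q')\quad\tilde{\mathbb P}\text{-a.s.}$$

Let $Q'$ increase to $Q^\circ$ along a sequence. The event that all the $\Theta_{Q'}$ vanish has full $\mathbb P$-probability. By Lemma 4.3, its intersection with $\{Z\ne\emptyset\}$ is $\tilde{\mathbb P}$-null. ∎

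*Proof of Corollary 1.4.* The process $B^H+B^{H'}$ has stationary increments, with spectral density
$$g=c_H|\lambda|^{-1-2H}+c_{H'}|\lambda|^{-1-2H'}.$$
Let $X$ be stationary with density $g\wedge1$. Then $\xi+B^H+B^{H'}$ has the law of $X+Y+\xi-X(0)$, where $Y$ is an independent smooth process.

Given $X$, the law of $\xi-X(0)$ is equivalent to that of $\xi$. By Lemma 3.2, $\xi+B^H+B^{H'}$ is thus equivalent to $X$ on $[0,T]$. This is a standard low-frequency reduction; compare [9]. The same reduction applies to $\xi+B^H$. Theorem 1.2 now gives the condition $2(H'-H)>(1-H)/2$, which is (1).

For (2), the first differing term in the two expansions has $\gamma=2$. The inequality $2>(d-H)/2$ holds exactly when $d\le4$. ∎
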